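\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{maintheo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dO}{\partial\Omega}
\newcommand{\Ob}{\overline\Omega}

\title{Null controllability of the Stokes system by the normal velocity at the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Stokes system in a bounded domain when the only control is the normal component of the velocity at the wall. In every smooth plane domain, a state can be driven to rest if and only if it is orthogonal to the eigenfunctions with constant pressure. In a generic three-dimensional domain, every state can be driven to rest. The time is arbitrary, and on an analytic boundary the control may act on an arbitrarily small part of each component. Local null controllability of the Navier--Stokes equations follows. The proof uses defect measures to bound high-frequency solutions by their pressure.
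\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Stokes system with a normal control}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be bounded, connected and smooth, with outer unit normal $n$. We consider a viscous fluid driven by blowing and suction through an open part $\Gamma_0$ of the wall:
\begin{equation}\label{stokes}
\begin{cases}
\partial_ty-\Delta y+\nabla\pi=0,\quad \dv y=0&\text{in }(0,T)\times\Omega,\\
y=f\,n&\text{on }(0,T)\times\dO,\\
y(0)=y_0.
\end{cases}
\end{equation}
A \emph{control} is a scalar function $f\in H^3(\R\times\dO)$, supported in $[0,T]\times\Gamma_0$, with $\int_{\dO}f(t)\,dS=0$ for all $t$. The state $y_0$ belongs to
\[H=\{u\in L^2(\Omega)^d:\ \dv u=0,\ u\cdot n=0\text{ on }\dO\}.\]
We ask whether one can achieve $y(T)=0$.

The adjoint state is observed only through its pressure. Let $\N\subset H$ be the closed span of the solutions of
\begin{equation}\label{over}
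-\Delta u=\lambda u,\quad \dv u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\dO,
\end{equation}
that is, of the Stokes eigenfunctions with constant pressure. No control affects the component of $y$ along $\N$. This space is infinite-dimensional in a disc or a solid of revolution.

When all components of the velocity are controlled, null controllability is well known (see \cite{FGIP}). Interior forces with vanishing components are treated in \cite{CG,CL,CFS}. Boundary controls are deduced from such results by enlarging the domain, which does not keep them normal.

Normal controls were studied by J.-L.~Lions and E.~Zuazua \cite{LiZ}, for a fluid moved by a vibrating shell. They proved \emph{approximate} controllability for generic analytic domains, and showed that it fails in a ball. A.~Osses and J.-P.~Puel \cite{OP} obtained the underlying unique continuation property in plane domains with a corner. The only \emph{null} controllability result that we know is due to S.~Chowdhury, D.~Mitra and M.~Renardy \cite{CMR}, for a periodic two-dimensional channel, where variables can be separated. To our knowledge the question has remained open in general domains. Since \eqref{over} always has local solutions, the answer depends on the global geometry of $\Omega$.

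Our approach comes from T.~Duyckaerts' work on magnetoelasticity \cite{Du}. There, defect measures and their polarization confine the undamped high frequencies to special rays. Controlling one more derivative of the dissipative term then makes the measures invariant in a second direction, which removes these rays. The price is a loss of derivatives, and we shall see that for a parabolic equation this loss is harmless.

Throughout the paper we assume:
\begin{itemize}
\item[(H)] either $\Gamma_0=\dO$, or $\dO$ is real analytic and $\Gamma_0$ meets each of its connected components.
\end{itemize}

\subsection{Plane domains}
\begin{maintheo}\label{th1}
Let $d=2$, $T>0$ and $y_0\in H$. There is a control such that $y(T)=0$ if and only if $y_0\perp\N$. In that case, for every $\beta>1$, it can be chosen so that
\begin{equation}\label{cost}
\|f\|_{H^3}\le Ce^{C/T^\beta}\|y_0\|_{L^2},\qquad C=C(\Omega,\Gamma_0,\beta).
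\end{equation}
The space $\N$ is finite-dimensional unless $\Omega$ is a disc or a concentric annulus.
\end{maintheo}

\begin{rem}
Let $\Omega$ be simply connected. Taking the vorticity in \eqref{over}, we see that $\N\ne\{0\}$ exactly when Schiffer's problem
\[\Delta\omega+\lambda\omega=0\text{ in }\Omega,\qquad \omega=1,\ \partial_n\omega=0\text{ on }\dO\]
has a solution for some $\lambda>0$. Thus \eqref{stokes} is null controllable if and only if $\Omega$ has the Pompeiu property. This covers every non-circular ellipse \cite{BST}, with control on any arc. It also covers every smooth non-analytic boundary \cite{Wi}, with control on the whole wall. The finiteness of $\dim\N$ is essentially Berenstein's theorem \cite{Be}. For recent examples of Schiffer domains other than discs, see \cite{Gu}.
\end{rem}

\subsection{Three-dimensional domains}
Assume that $\dO$ has no contact of infinite order with its tangents. The generalized bicharacteristic flow of $|\xi|^2/2$ is then well defined \cite[\S24.3]{Ho}. We call \emph{rays} its trajectories of unit speed. For $x,y\in\dO$, let
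\[K_x=dn(x),\qquad D(x,y)=\det\big(n(x),n(y),y-x\big).\]

\begin{Def}\label{defG}
A ray is \textbf{planar} if its direction stays orthogonal to a fixed nonzero vector. A periodic planar ray which meets $\dO$ only transversally is \textbf{non-degenerate} in each of the following cases:
\begin{enumerate}
\item[(i)] it contains a chord $[x,y]$ such that $dD(x,y)\neq0$;
\item[(ii)] it runs back and forth along a chord $[x,y]$ of length $\ell$, the operators $P=2(I-\ell K_x)$ and $Q=2(I-\ell K_y)$ on $(y-x)^\perp$ do not commute, and $P$, $Q$, $QP-4I$ are invertible.
\end{enumerate}
We say that $\Omega$ satisfies \textbf{(G)} if it has no contact of infinite order with its tangents, has at most countably many planar rays up to time translation, and all of them are periodic, transversal and non-degenerate.
\end{Def}

To speak of generic domains, fix a smooth domain $\Omega_0$ and a closed ball $\mathcal B$ containing $\overline\Omega_0$ in its interior. Let $\mathcal X$ be either $C^\infty(\mathcal B,\R^3)$ or the Fr\'echet space of real entire maps. Set
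\[\mathcal U=\{\vartheta\in\mathcal X:\ \|\vartheta\|_{C^1(\mathcal B)}<1/4\},\qquad\Omega_\vartheta=(\mathrm{id}+\vartheta)(\Omega_0).\]
With the second choice, all the $\Omega_\vartheta$ are analytic if $\Omega_0$ is.

\begin{maintheo}\label{th2}
Let $d=3$.

{\bf a)} If $\Omega$ satisfies {\rm(G)}, then $\N$ is finite-dimensional. For every $T>0$, a state $y_0$ can be driven to zero if and only if $y_0\perp\N$, and \eqref{cost} holds for every $\beta>1$.

{\bf b)} For $\vartheta$ in a residual subset of $\mathcal U$, the domain $\Omega_\vartheta$ satisfies {\rm(G)} and $\N=\{0\}$. For these domains \eqref{stokes} is null controllable in any time.
\end{maintheo}

\begin{rem}
Planar rays cannot be avoided: any double normal chord and any triangular billiard orbit is planar. We do not treat three-dimensional domains violating (G), partial controls on non-analytic boundaries, or the endpoint $\beta=1$.
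\end{rem}

\subsection{The Navier--Stokes equations}
Let $V=H\cap H^1_0(\Omega)^d$.

\begin{maintheo}\label{th3}
Assume that $\N=\{0\}$, and that $\Omega$ satisfies {\rm(G)} if $d=3$. Add the term $(y\cdot\nabla)y$ to the first equation of \eqref{stokes}. For every $T>0$ and every $y_0$ small enough in $V$, there are a control $f$ and a solution $y\in L^2(0,T;H^2)\cap H^1(0,T;L^2)$ such that $y(T)=0$.
\end{maintheo}

Section \ref{s2} reduces Theorems \ref{th1}, \ref{th2}\,a) and \ref{th3} to a high-frequency inequality. Section \ref{s3} introduces the defect measures. The inequality is proved in Section \ref{s4} for $d=2$ and in Section \ref{s5} for $d=3$. Section \ref{s6} proves Theorem \ref{th2}\,b). The appendix contains the only argument that uses analyticity of the boundary.

\section{Observability inequality for the pressure}\label{s2}

\subsection{Notations and preliminary results}
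We write $\|\cdot\|$ for $L^2$ norms, and complexify all spaces when convenient. Let $A$ be the Stokes operator on $H$, with Dirichlet condition and first eigenvalue $\lambda_1>0$. Let $E_k$ be its spectral subspace for $[0,k^2]$. Both $\N$ and $\N^\perp$ are invariant under functions of $A$.

Fix a smooth $\chi:\dO\to[0,1]$, supported in $\Gamma_0$ and equal to $1$ on an open set $\Gamma_1$ that meets every component of $\dO$. If $\Gamma_0=\dO$, take $\Gamma_1=\dO$. For $u\in D(A)$, define the harmonic function $p(u)$ and the observation $Bu$ by
\[Au=-\Delta u+\nabla p(u),\qquad\int_{\dO}\chi\,p(u)\,dS=0,\qquad Bu=p(u)|_{\Gamma_1}.\]
We use the regularity estimates $\|u\|_{H^{2r}}+\|p(u)\|_{H^{2r-1}}\le C_r\|A^ru\|$, $r\geq1$.

System \eqref{stokes} is solved by subtracting the stationary Stokes flow with boundary value $f(t)n$. If $u=0$ on $\dO$ and $\dv u=0$, then $n\cdot\partial_nu=0$. Green's formula therefore gives, for $u_0\in H$,
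\begin{equation}\label{dual}
(y(T),u_0)=(y_0,e^{-TA}u_0)+\int_0^T\!\!\int_{\dO}f(T-t)\,p(e^{-tA}u_0)\,dS\,dt.
\end{equation}
The integral vanishes for $u_0\in\N$. Hence the condition $y_0\perp\N$ is necessary, and it implies $y(T)\perp\N$.

The next lemma is proved in the appendix.

\begin{lem}\label{small}
For $k\ge1$ and $v\in E_k$, $\ \|\nabla p(v)\|\le e^{-k}\|v\|+e^{Ck}\|Bv\|$.
\end{lem}

\subsection{Results}
Let $F(\kappa,\eta)$ be the spectral subspace of $\sqrt A$ for $[\kappa-\eta,\kappa+\eta]$.

\begin{prop}[High-frequency inequality]\label{HF}
Assume that $d=2$, or that $d=3$ and {\rm(G)} holds. There are $\eta,T_0,\kappa_0,C>0$ such that
\begin{equation}\label{hf}
\|u\|\le C\sup_{|t|\le T_0}\big\|\nabla p\big(e^{-itA/(2\kappa)}u\big)\big\|
\end{equation}
for all $\kappa\ge\kappa_0$ and $u\in F(\kappa,\eta)\cap\N^\perp$. The restriction to $\N^\perp$ is needed only if $\Omega$ is a disc or a concentric annulus.
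\end{prop}

The last sentence gives the assertions on $\dim\N$. In the rest of this section we assume Proposition \ref{HF} and construct the controls. The use of high-frequency wave estimates to control parabolic equations is in the spirit of \cite{DM}. The time iteration follows \cite{LR,Mi}, and its nonlinear version is a form of the argument of \cite{LTT}.

\subsection{A spectral inequality}
\begin{lem}\label{spec}
Let $1<\gamma<2$. There is $M>0$ such that, for large $k$ and $u\in E_k\cap\N^\perp$,
\[\|u\|\le e^{Mk^\gamma}\max_{0\le m\le k^\gamma}\|B(A/k^2)^mu\|.\]
\end{lem}

\begin{proof}
Decrease $\eta$ so that $\eta\le\sqrt{\lambda_1}/2$ and each window $[\kappa-\eta,\kappa+\eta]$ with $\kappa\le\kappa_0$ contains at most one eigenvalue of $\sqrt A$. The map $u\mapsto\nabla p(u)$ is injective on the intersection of an eigenspace with $\N^\perp$. Hence \eqref{hf} holds on $\N^\perp$ for all $\kappa\ge\sqrt{\lambda_1}$.

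Let $\kappa_j=\sqrt{\lambda_1}+j\eta$, $j\ge0$. Take a partition of unity $(g_j)$ on $[\sqrt{\lambda_1},\infty)$ made of translates of one smooth function, with $g_j$ supported in the window of center $\kappa_j$. For $|t|\le T_0$, the functions
\[g(s)=g_j(s)e^{-its^2/(2\kappa_j)}\]
vanish near $0$ and have all their derivatives bounded, uniformly in $j$ and $t$.

Thus $\alpha\mapsto g(k|\cos\alpha|)$ is smooth, even and $\pi$-periodic, and its derivative of order $r$ is $O(k^r)$. Truncating its series in $\cos2m\alpha$ at $m\le k^\gamma$ makes an error $O(k^{r-\gamma(r-1)})$ for every $r$. Now $\cos2m\alpha=T_m(2\cos^2\alpha-1)$, where $T_m$ is the Chebyshev polynomial, and the absolute values of the coefficients of $T_m(2X-1)$ have sum at most $6^m$. We obtain a polynomial $q$ of degree at most $k^\gamma$, with coefficients at most $e^{Ck^\gamma}$, such that
\[\sup_{0\le\lambda\le k^2}|g(\sqrt\lambda)-q(\lambda/k^2)|=O(k^{-\infty}).\]

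Apply Lemma \ref{small} to $q(A/k^2)u$, and the bound $\|\nabla p(v)\|\le Ck^2\|v\|$, $v\in E_k$, to the error. With \eqref{hf} this yields
\[\|g_j(\sqrt A)u\|\le O(k^{-\infty})\|u\|+e^{Ck^\gamma}\max_{m\le k^\gamma}\|B(A/k^2)^mu\|.\]
It remains to sum over the $O(k)$ relevant values of $j$.
\end{proof}

\subsection{Construction of the controls}
Fix $\beta>1$ and define $\gamma\in(1,2)$ by $\beta=\gamma/(2-\gamma)$. We may assume $T\le1$.

\begin{lem}\label{step}
There is $R\ge1$ such that, for $0<T\le1$ and $y_0\in\N^\perp$, some control satisfies
\[\|f\|_{H^3}\le e^{R/T^\beta}\|y_0\|,\qquad\|y(T)\|_V\le e^{-2/T^\beta}\|y_0\|.\]
\end{lem}

\begin{proof}
Let $u_0\in\N^\perp$, $\|u_0\|=1$. Let $\varepsilon$ be the supremum of the integral in \eqref{dual} over controls of norm at most $1$ supported in $[T/4,3T/4]\times\operatorname{supp}\chi$. Below, $c$ denotes various fixed exponents.

Take $f(T-t)=\varphi(t/T)\chi\,p(e^{-tA}u_0)$, where $\varphi\in C_0^\infty(1/4,3/4)$ is nonnegative and equals $1$ on $[1/3,2/3]$. This function has zero mean on $\dO$ and $H^3$ norm at most $CT^{-c}$. Hence $\Psi(t)=Be^{-tA}u_0$ satisfies
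\[\int_{T/3}^{2T/3}\|\Psi(t)\|^2dt\le CT^{-c}\varepsilon.\]

The function $\Psi$ is holomorphic for $\operatorname{Re}t>0$, and $\|\Psi(t)\|\le C/\operatorname{Re}t$. In particular $\|\Psi'\|\le CT^{-2}$ on $[T/3,2T/3]$, so that $\|\Psi\|\le CT^{-c}\varepsilon^{1/3}$ there. Apply the two-constants theorem in the half-plane $\operatorname{Re}t>T/4$ slit along this interval. It gives $\|\Psi\|\le CT^{-c}\varepsilon^\delta$ on the disc $|t-T|\le T/2$, with a fixed $\delta\in(0,1)$. By Cauchy's inequalities,
\[\|\Psi^{(m)}(T)\|\le CT^{-c}m!\,(2/T)^m\varepsilon^\delta.\]

Let $k=LT^{-1/(2-\gamma)}$ with $L$ large, so that $k^\gamma=L^\gamma T^{-\beta}$ and $Tk^2=L^2T^{-\beta}$. Let $u$ be the projection of $e^{-TA}u_0$ on $E_k$. For $m\le k^\gamma$ we have $m+1\le Tk^2/2$, hence
\[\|B(A/k^2)^mu\|\le k^{-2m}\|\Psi^{(m)}(T)\|+Ck^2e^{-Tk^2}\le CT^{-c}\varepsilon^\delta+Ck^2e^{-Tk^2}.\]
Also $\|e^{-TA}u_0-u\|\le e^{-Tk^2}$. Since $\gamma<2$, Lemma \ref{spec} and Young's inequality give, for $L$ large and fixed,
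\[\|e^{-TA}u_0\|\le e^{R/T^\beta}\varepsilon+e^{-3/T^\beta}\|u_0\|.\]

By \eqref{dual} and the Hahn--Banach theorem, there is a control with $\|f\|_{H^3}\le e^{R/T^\beta}\|y_0\|$ and $\|y(T)\|\le e^{-3/T^\beta}\|y_0\|$. Use this on $[0,T/2]$, then let the solution evolve freely. The bound $\|A^{1/2}e^{-TA/2}\|\le T^{-1/2}$ gives the lemma, with a larger $R$.
\end{proof}

Split $[0,T)$ into consecutive intervals of lengths $\tau_j=(1-b)b^jT$, where $b^{-\beta}=1+1/(3R)$. Then
\begin{equation}\label{tau}
3R\,\tau_{j+1}^{-\beta}=(3R+1)\tau_j^{-\beta}.
\end{equation}
Apply Lemma \ref{step} on each interval, and let $y_j\in\N^\perp$ be the state at the beginning of the $j$th one. By \eqref{tau},
\[\|y_j\|\le\exp(3R\tau_0^{-\beta}-3R\tau_j^{-\beta})\|y_0\|.\]
The norms of the successive controls are summable, with sum at most $e^{C/T^\beta}\|y_0\|$, and $y(T)=0$. This proves Theorems \ref{th1} and \ref{th2}\,a).

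\begin{proof}[Proof of Theorem \ref{th3}]
On an interval of length at most $1$, let $W=L^2(H^2)\cap H^1(L^2)\cap C(H^1)$. One has
\[\|(y\cdot\nabla)y'\|_{L^2(L^2)}\le C\|y\|_W\|y'\|_W\]
with a uniform constant. Set $a_j=\|y_j\|_V$, and use on the $j$th interval the control given by Lemma \ref{step} for $y_j$. After increasing $R$ (before choosing $b$), the linear solution has $W$ norm at most $e^{R/\tau_j^\beta}a_j$. If this number is small, a contraction argument produces the nonlinear solution, with a quadratic correction that vanishes on $\dO$. Therefore
\[a_{j+1}\le e^{-2/\tau_j^\beta}a_j+Ce^{2R/\tau_j^\beta}a_j^2.\]
By \eqref{tau}, for a small fixed $\delta_0$, the bound $a_j\le\delta_0e^{-3R/\tau_j^\beta}$ passes from $j$ to $j+1$. It holds for $j=0$ if $y_0$ is small. The norms of the controls and of the solutions are then summable, and $y(T)=0$.
\end{proof}

\section{Defect measures}\label{s3}

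\subsection{Existence and propagation}
We denote by $\Op$ the semiclassical Weyl quantization, cut off inside $\Omega$ for symbols supported there. We use two known results on the scalar Dirichlet problem. For the first, see \cite{GL,BL}, and \cite{GSW} for the semiclassical version with a source term.

\begin{prop}\label{GLp}
Let $v=v_h\in H^2\cap H_0^1(\Omega)$ be bounded in $L^2$, with $\|(h^2\Delta+1)v\|=o(h)$. Then $h\partial_nv$ is bounded in $L^2(\dO)$. Along a subsequence, the extension of $v$ by zero has a semiclassical measure $\mu$ on $\Ob\times S^{d-1}$, of mass $\lim\|v\|^2$, and $h\partial_nv$ has a semiclassical measure $\nu$ on $\{|\xi'|\le1\}\subset T^*\dO$. Moreover:

{\bf a)} For smooth $a$, with $s=\sqrt{1-|\xi'|^2}$ and the quotient extended continuously to $s=0$,
\[2\int\xi\cdot\nabla_xa\,d\mu=\int\frac{a(x,\xi'+sn)-a(x,\xi'-sn)}{2s}\,d\nu.\]

{\bf b)} If $\dO$ has no contact of infinite order with its tangents, $\mu$ does not charge the transversal boundary points and is invariant under the generalized flow $\Phi_t$.
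\end{prop}

The second is Egorov's theorem with transversal reflections (see \cite[Appendix A]{DZ}). Let $U(t)=e^{ith\Delta/2}$, with Dirichlet condition.

\begin{prop}\label{Eg}
Let $a\in C_0^\infty(\Omega\times(\R^d\setminus0))$ and $t\in\R$. Assume that the trajectories issued from $\operatorname{supp}a$ meet $\dO$ only transversally between the times $0$ and $t$, and lie in $\Omega$ at time $t$. Then
\[\Op(a)=U(-t)\Op(a\circ\Phi_{-t})U(t)+O_{L^2\to L^2}(h).\]
\end{prop}

\subsection{A second direction of invariance}
The following lemma is our version of the commutator argument of \cite[\S6.2]{Du}. An equation satisfied up to $o(1)$ only restricts the support of the measure. Satisfied up to $O(h)$, it also forces the measure to spread.

\begin{lem}\label{second}
Let $v$ be bounded in $L^2(\Omega)$, with semiclassical measure $\mu$, and let $\rho_0\in\Omega\times S^{d-1}$. Let $F$ be a real smooth function near $\rho_0$, homogeneous of degree $0$ in $\xi$, with $dF(\rho_0)\ne0$. Assume that $\|\Op(aF)v\|=O(h)$ for every smooth $a$ supported near $\rho_0$. Then $\mu$ does not charge a short arc of the ray through $\rho_0$.
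\end{lem}

\begin{proof}
By homogeneity, $dF(\rho_0)$ is not a multiple of $d|\xi|$. So the Hamiltonian field of $F$ is not tangent to the ray at $\rho_0$. Choose $G$ vanishing on the ray, with $\{F,G\}>0$ near $\rho_0$.

Let $a$ be real and equal to $1$ near $\rho_0$, and set $S=\Op(aF)$. For real $b$ supported in the interior of $\{a=1\}$,
\[\big|\big([S,\Op(b)]v,v\big)\big|\le2\|Sv\|\,\|\Op(b)v\|.\]
Dividing by $h$ and passing to the limit, we get
\[\Big|\int\{F,b\}\,d\mu\Big|\le C\sup|b|,\]
with $C$ independent of $b$. Take $b=\epsilon\psi(G/\epsilon)b_0$, where $\psi\in C_0^\infty(\R)$, $\psi'(0)=1$, and $b_0\ge0$ is a cutoff near $\rho_0$. As $\epsilon\to0$, dominated convergence gives $\int_{\{G=0\}}b_0\{F,G\}\,d\mu=0$.
\end{proof}

\subsection{Introduction of the measures}
Assume that Proposition \ref{HF} fails. There are then sequences $h=1/\kappa\to0$, $\eta\to0$ and $u\in F(\kappa,\eta)$ such that
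\begin{equation}\label{contra}
\|u\|=1,\qquad\sup_{|t|\le T_0}\|\nabla p(e^{-ithA/2}u)\|\to0\quad\text{for every }T_0.
\end{equation}
If $\Omega$ is a disc or an annulus, we also have $u\perp\N$. Since
\[-(h^2\Delta+1)u=(h^2A-1)u-h^2\nabla p(u)=o(h),\]
Proposition \ref{GLp} applies to $e\cdot u$ for every fixed $e\in\R^d$. After extraction, the corresponding measures are $\mu_e=(\mathsf Me\cdot e)\,\mu$. Here $\mu$ is a probability measure and $\mathsf M(x,\xi)$ is a real symmetric nonnegative matrix of trace $1$. The extension of $u$ by zero is divergence free, so
\begin{equation}\label{pol}
\mathsf M(x,\xi)\,\xi=0\qquad\mu\text{-almost everywhere.}
\end{equation}
We shall reach a contradiction in the next two sections.

\section{Plane domains}\label{s4}
The argument is a measure-theoretic form of Berenstein's \cite{Be}. It is also close to the analysis of plane thermoelasticity by G.~Lebeau and E.~Zuazua \cite{LZ}.

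\subsection{The boundary measure}
Let $C_1,\dots,C_J$ be the components of $\dO$, let $\tau$ be the unit tangent, and let $\omega=\operatorname{curl}u$. On $\dO$ we have $\partial_nu=\pm\omega\tau$. The identity $Au\cdot n=0$ reads $\partial_\tau\omega=\pm\partial_np(u)$. Since $p(u)$ is harmonic,
\[\|\partial_\tau\omega\|_{H^{-1/2}(\dO)}\le C\|\nabla p(u)\|\to0.\]
As $h\omega$ is bounded in $L^2(\dO)$, a subsequence converges strongly in $L^2(C_j)$ to a constant. Let $c_j$ be the squared modulus of this constant. The sum of the boundary measures of the two components of $u$ is then $c_j\,ds$ on $C_j$, carried by $\xi'=0$. Proposition \ref{GLp}\,a) becomes
\begin{equation}\label{flux}
4\int\xi\cdot\nabla_xa\,d\mu=\sum_jc_j\int_{C_j}\big(a(x,n)-a(x,-n)\big)\,ds.
\end{equation}
The choice $a=x\cdot\xi$ shows that some $c_j$ is positive. We fix such a $j$.

\subsection{Normal chords}
We use the following test functions. Let $x_0\in C_j$ and $\theta=-n(x_0)$. Take $t_-<0$ close to $0$, and $t_+>0$ with $x_0+t_+\theta\notin\Ob$. Let $L(x,\xi)$ be the oriented line through $x$ with direction $\xi$, and set
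\begin{equation}\label{tube}
a(x,\xi)=b\big(L(x,\xi)\big)\,\varphi\big((x-x_0)\cdot\xi\big).
\end{equation}
Here $\varphi\geq0$ equals $1$ on $[t_-,t_+]$ and is supported in a slightly larger interval, and $b$ is supported close to $L(x_0,\theta)$. Then $\xi\cdot\nabla_xa=0$ on $\Ob\times S^1$, so the left side of \eqref{flux} vanishes.

Let $\ell(x_0)$ be the largest $t$ such that $[x_0,x_0+t\theta]\subset\Ob$, and let $y(x_0)=x_0+\ell(x_0)\theta$. We claim that $n(y(x_0))=\theta$.

Suppose not. No earlier point of the segment is a boundary point with outer normal $\theta$, since the line would leave $\Ob$ there. We can thus choose $t_+$ slightly larger than $\ell(x_0)$ so that the same is true up to $t_+$. If the support of $b$ is small, then $a(x,n(x))=0$ on all of $\dO$. For $b\ge0$ positive at $L(x_0,\theta)$, the right side of \eqref{flux} is then negative. This contradiction proves the claim.

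Thus each $x\in C_j$ is the origin of a unique chord contained in $\Ob$ and normal at both ends. The lengths of these chords are bounded below, and a limit of such chords is again one. Hence $\ell$ is continuous. It is smooth by the implicit function theorem. Write $dn/ds=K\tau$. Then
\[\frac{dy}{ds}=(1-\ell K)\tau-\ell'n.\]
This vector is orthogonal to $n(y)=-n(x)$. So $\ell$ is constant, and $y$ maps $C_j$ into one component $C_i$.

\subsection{Conclusion of the proof}
Use \eqref{tube} with $t_+$ slightly larger than $\ell$. Only neighborhoods of $x_0$ and $y(x_0)$ contribute to \eqref{flux}, and we obtain
\[c_j\int_{\text{near }x_0}b\big(L(x,-n)\big)\,ds=c_i\int_{\text{near }y(x_0)}b\big(L(y,n)\big)\,ds.\]
In particular $c_i>0$. The construction above therefore applies to $C_i$, and gives a smooth inverse of the map $y$. Changing variables, and using that $b$ is arbitrary, we find
\[c_j=c_i\,|1-\ell K|\quad\text{on }C_j.\]
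So $K$ is constant. The curve $C_j$ is a circle, $C_i$ is concentric with it or equal to it, and $\Ob$ contains the region swept by the chords. Hence $\Omega$ is a disc or a concentric annulus.

In that case $u\perp\N$. In polar coordinates $(r,\phi)$, the fields $v(r)e_\phi$ form an $A$-invariant subspace on which the pressure vanishes, so they lie in $\N$. Thus the angular mean of $u\cdot e_\phi$ is zero for every $r$. It follows that $\int_{C_j}\omega\,ds=0$, so $c_j=0$. This contradiction proves Proposition \ref{HF} for $d=2$.

\section{Three-dimensional domains}\label{s5}

\subsection{Condition on the supports}
This first step is the polarization argument of \cite{LZ,BL}. By Proposition \ref{GLp}\,b), all the measures $\mu_e$ are invariant. Hence $\mathsf M\circ\Phi_t=\mathsf M$ almost everywhere, for each $t$.

Let $\theta_t(\rho)$ be the unit direction of $\Phi_t(\rho)$. By \eqref{pol}, for almost every $\rho$ we have $\mathsf M(\rho)\theta_t(\rho)=0$ for all rational $t$. Any nonzero vector in the range of $\mathsf M(\rho)$ is then orthogonal to all the directions of the ray. So $\mu$ is carried by planar rays.

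By (G), these rays are countable in number and periodic. By invariance, it is enough to show that each of them contains an interior arc of measure zero.

\subsection{Gain of one derivative}
Fix an interior point $\rho_0$ of a planar ray. We write $\mathsf g\cdot u\approx0$ if $\|\sum_j\Op(a\mathsf g_j)u_j\|=O(h)$ for every smooth $a$ supported near $\rho_0$. By the symbolic calculus, such relations may be added and multiplied by smooth functions.

\begin{lem}\label{gain}
If $\Phi_t(\rho_0)$ is an interior point, then $\theta_t\cdot u\approx0$.
\end{lem}

\begin{proof}
The function $v(t)=e^{-ithA/2}u$ vanishes on $\dO$ and solves $2i\partial_tv=h(-\Delta v+\nabla p(v))$. Duhamel's formula and \eqref{contra} give $\|U(t)u-v(t)\|=o(h)$. Since $\dv v(t)=0$,
\[\sum_j\Op\big((a\circ\Phi_{-t})\,\xi_j/|\xi|\big)U(t)u_j=O(h).\]
The ray is transversal, so Proposition \ref{Eg} applies to the symbols $a\,\theta_{t,j}$ and gives the result.
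\end{proof}

Near $\rho_0$, each $\theta_t$ is a smooth function of the oriented line $L(x,\xi)$. In particular it is homogeneous of degree $0$.

\subsection{Rays of type (i)}
Take $\rho_0$ on the chord $[x,y]$ of Definition \ref{defG}. The endpoints of the nearby chords are local coordinates on the space of lines. Let $\theta$ be the direction of such a chord. The previous and the next directions are
\[\theta_-=\theta-2(\theta\cdot n(x))n(x),\qquad\theta_+=\theta-2(\theta\cdot n(y))n(y).\]
Let $\Theta$ be the matrix with rows $\theta_-,\theta,\theta_+$. By Lemma \ref{gain}, $\Theta u\approx0$. Multiplying by the adjugate matrix, we get $(\det\Theta)u_j\approx0$ for $j=1,2,3$.

Now $\det\Theta$ is the product of $D(x,y)$ by a nonvanishing smooth function. At $\rho_0$ we have $D=0$, because the ray is planar, and $dD\ne0$. Lemma \ref{second} applies to each $u_j$, and shows that $\mu$ does not charge the ray.

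\subsection{Rays of type (ii)}
Here $dD=0$, and more reflections are needed. Choose coordinates in which the chord is parallel to $e_3$ and is traveled upwards at $\rho_0$. Write $u=(u',u_3)$.

For a nearby trajectory, let $q_m\in\R^2$ be the horizontal displacement of its $m$th reflection point. Let $\theta^m$ be its direction between the reflections $m$ and $m+1$. We number them so that $\rho_0$ lies between the reflections $0$ and $1$, and exchange $P$ and $Q$ if necessary so that $P$ corresponds to even $m$. Linearizing the law of reflection gives, to first order,
\[q_{m+1}+q_{m-1}=\begin{cases}Pq_m,&m\text{ even},\\Qq_m,&m\text{ odd}.\end{cases}\]

Set $s_m=(\theta^m)'/\theta_3^m$. Lemma \ref{gain} gives $s_m\cdot u'+u_3\approx0$. Hence the functions $G_m=(-1)^m\ell\,(s_m-s_{m-1})$ satisfy
\begin{equation}\label{Gm}
G_m\cdot u'\approx0.
\end{equation}
They vanish at $\rho_0$, and their linear parts are $d_m=q_{m+1}-q_{m-1}$. In particular
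\[d_0=2q_1-Pq_0,\qquad d_1=Qq_1-2q_0.\]
Since $QP-4I$ is invertible, $w=(G_0,G_1)\in\R^4$ is a system of local coordinates on the space of lines.

The recurrence for $q_m$ shows that $d_{m+1}+d_{m-1}$ equals $Qd_m$ for even $m$ and $Pd_m$ for odd $m$. Therefore
\begin{align*}
Qd_0&=d_1+d_{-1},&Pd_1&=d_2+d_0,\\
PQd_0&=d_2+2d_0+d_{-2},&QPd_1&=d_3+2d_1+d_{-1},\\
QPQd_0&=d_3+3d_1+3d_{-1}+d_{-3},&PQPd_1&=d_4+3d_2+3d_0+d_{-2}.
\end{align*}
The matrices $I,Q,QPQ$ are symmetric. They are independent, because $Q$ is not scalar and $[Q,QPQ]=Q[Q,P]Q\ne0$. The matrix $PQ$ is not symmetric. So $I,Q,PQ,QPQ$ is a basis of the $2\times2$ matrices, and so is $I,P,QP,PQP$. Consequently $d_{-3},\dots,d_4$ form a basis of the space of linear maps from $\R^4$ to $\R^2$.

Write $G_m(w)=\Lambda_m(w)w$, with smooth $2\times4$ matrices $\Lambda_m$. For small $w$, the matrices $\Lambda_{-3}(w),\dots,\Lambda_4(w)$ still form a basis. Hence, for $j=1,2$, there are smooth scalar functions $c_{j,m}$ such that
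\[w_1e_j=\sum_{m=-3}^4c_{j,m}(w)\,G_m(w).\]
By \eqref{Gm}, $w_1u_j\approx0$ for $j=1,2$. Lemma \ref{second} shows that $\mu_{e_1}$ and $\mu_{e_2}$ do not charge the ray. Neither does $\mu_{e_3}$, by \eqref{pol}.

We conclude that $\mu=0$, which is a contradiction. Proposition \ref{HF} is proved.

\section{Generic domains}\label{s6}
We prove Theorem \ref{th2}\,b). The use of multijet transversality for billiards follows V.~Petkov and L.~Stoyanov \cite{PS}.

\subsection{Transversality}
Let $J^r$ be the algebraic manifold of $r$-jets of oriented surfaces in $\R^3$. Thus $J^1=\{(x,n)\}$ and $J^2=\{(x,n,K)\}$.

\begin{lem}\label{trans}
Let $\mathcal W\subset(J^r)^m$ be semialgebraic. For $\vartheta$ in a residual subset of $\mathcal U$, the set of $m$-tuples of distinct points of $\dO_\vartheta$ whose jets belong to $\mathcal W$ is at most countable if $\operatorname{codim}\mathcal W\ge2m$. It is empty if $\operatorname{codim}\mathcal W>2m$.
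\end{lem}

\begin{proof}
Write $\mathcal W$ as a finite union of submanifolds. It suffices to obtain transversality to each of them. On compact subsets of the source and of a submanifold, transversality is an open condition on $\vartheta$. By Hermite interpolation, adding to $\vartheta$ polynomials of a fixed large degree produces any variation of the jets at $m$ distinct points. Sard's theorem then gives density. We conclude by taking a countable intersection.
\end{proof}

We use this lemma for countably many sets $\mathcal W$, and write $\Omega$ for $\Omega_\vartheta$.

\subsection{Planar rays are periodic}
Near a boundary point, represent $\dO$ as a graph $x_3=g(x_1,x_2)$ over its tangent plane. The orthonormal frame depends on one parameter. Each of the two systems
\[\partial_1^jg(0)=0\quad(2\le j\le5),\qquad\qquad\partial_1^j\partial_2g(0)=0\quad(1\le j\le4)\]
consists of four independent conditions. The set of jets satisfying one of them in some frame has codimension at least $3$, so it is generically avoided.

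Avoiding the first system excludes contacts of infinite order. Avoiding the second shows that, for every plane $\Pi$ with normal $e$, the compact set
\[Z_\Pi=\{x\in\dO\cap\Pi:\ n(x)\cdot e=0\}\]
is finite. Indeed, at an accumulation point we may take $e=e_2$, and then $\partial_2g(x_1,0)$ vanishes to infinite order.

Consider a ray contained in $\Pi$. Locally, it consists of finitely many straight segments and strictly gliding arcs \cite[\S24.3]{Ho}. On a strictly gliding arc the acceleration is a nonzero multiple of $n$, so the arc would lie in $Z_\Pi$. This is impossible. At a transversal reflection the jump of the direction is a nonzero multiple of $n$, so the reflection point lies in $Z_\Pi$. The ray is thus a broken line with vertices in a finite set. Some oriented side occurs twice, and by uniqueness the ray is periodic.

\subsection{Planar rays are non-degenerate}
Consider closed polygons with $m\ge2$ distinct vertices on $\dO$, which obey the law of reflection at each vertex. There are countably many possible orders of visit of the vertices. For each order, the positions of the vertices determine all the normals up to sign. This is a condition of codimension at least $2m$. By Lemma \ref{trans}, there are generically at most countably many such polygons, and any further nontrivial algebraic condition on the positions or on the curvatures is avoided.

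In particular, no four vertices are coplanar and no three are collinear. No side is tangent to $\dO$ at a further point either, since this adds one point and three conditions. A planar ray is therefore transversal and has $m=2$ or $m=3$.

If $m=2$, the ray is a double normal. The failure of (ii) is a nontrivial algebraic condition on $(K_x,K_y)$, so it is avoided.

If $m=3$, there is a chord $[x,y]$ which is not normal at $y$. The vector $e=n(y)\times(y-x)$ is nonzero and orthogonal to the plane of the ray, so it is tangent to $\dO$ at $x$. For a tangent vector $\delta x$,
\[\partial_xD(x,y)\,\delta x=K_xe\cdot\delta x-\det\big(n(x),n(y),\delta x\big).\]
The vanishing of this differential prescribes $K_xe$, and so it is avoided. Thus (i) holds, and (G) is generic.

\subsection{Nullity of $\N$}
We recall the classical argument (see \cite{Da,Uh}). If $\lambda$ is a simple eigenvalue of the scalar Dirichlet Laplacian, a solution of \eqref{over} has the form $\phi\,e$, with $e$ constant. Then $e\cdot\nabla\phi=0$, and the solution vanishes. It thus suffices to check that the Dirichlet spectrum is generically simple for our spaces of deformations.

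Simplicity of the first $j$ eigenvalues is an open condition. Let $\phi_1,\phi_2$ be orthonormal real eigenfunctions with the same eigenvalue, and suppose that no polynomial variation of $\vartheta$ splits it to first order. The corresponding normal velocities are dense in $C(\dO)$. Hadamard's formula then gives
\[(\partial_n\phi_1)^2=(\partial_n\phi_2)^2,\qquad\partial_n\phi_1\,\partial_n\phi_2=0\quad\text{on }\dO.\]
So $\partial_n\phi_1=0$, which is impossible. Multiplicities can therefore be lowered one step at a time by arbitrarily small perturbations. This gives density for each $j$, and completes the proof of Theorem \ref{th2}.

\section{Appendix: proof of Lemma \ref{small}}
Let $v\in E_k$, $\|v\|=1$, and $p=p(v)$. Since $p$ is harmonic and $\|p\|_{H^1(\dO)}\le Ck^4$,
\[\|\nabla p\|\le C\|p\|_{H^{1/2}(\dO)}\le Ck^2\|p\|_{L^2(\dO)}^{1/2}.\]
By Young's inequality, it is enough to find $C$ and $\delta\in(0,1]$ such that
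\begin{equation}\label{good}
\|p\|_{L^2(\mathcal O)}\le e^{Ck}\|Bv\|^\delta
\end{equation}
for $\mathcal O=\dO$. This is trivial if $\Gamma_0=\dO$, so we assume that $\dO$ is analytic. We use tangential analytic fields as in \cite{Ko}, and propagation of smallness as in \cite{AE}.

\subsection{Tangential derivatives}
The solution of $-\Delta\psi=1$, $\psi|_{\dO}=0$, is analytic in a neighborhood of $\Ob$, and $\nabla\psi\ne0$ on $\dO$. The fields $\partial_a\psi\,e_b-\partial_b\psi\,e_a$ are analytic, divergence free and tangent to $\dO$, and they span its tangent spaces. Let $Z$ be one of them, $\phi_t$ its flow, and $\mathcal L$ the Lie derivative along $Z$. The operator $\mathcal L$ preserves the smooth divergence-free fields that vanish on $\dO$.

Set $v_m=(A/k^2)^mv$ and $p_m=p(v_m)$. Then $\|v_m\|\le1$ and
\[-\Delta v_m+\nabla p_m=k^2v_{m+1}.\]
Pull this equation back by $\phi_t$. The coefficients of the new equation are analytic in $t$, uniformly on $\Ob$, so their $i$th derivatives at $t=0$ are bounded by $C_0^i\,i!$ for $i\ge1$. Differentiate $j$ times at $t=0$, and apply the $H^2$ estimate for the stationary Stokes problem. The finite numbers
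\[Y_j=\sup_m\big(\|\mathcal L^jv_m\|_{H^2}+\|\nabla Z^jp_m\|\big)\]
then satisfy
\[Y_j\le C\sum_{i=1}^j(C_0j)^iY_{j-i}+Ck^2\sup_m\|\mathcal L^jv_m\|.\]
The last supremum is at most $CY_{j-2}$ if $j\ge2$, and at most $Ck^j$ if $j\le1$. By induction, for a large fixed $M$,
\[Y_j\le\big(M(j+k)\big)^{j+2}.\]

For $j\ge1$, the function $Z^jp$ has zero mean in $\Omega$. The Poincar\'e and trace inequalities, together with $(j+k)^{j+2}\le(j+2)!\,e^{j+k}$, give
\[\|Z^jp\|_{L^2(\dO)}\le C^{j+1}j!\,e^k.\]
This also holds for $j=0$, by the normalization of $p$. The flow preserves the measure $dS/|\nabla\psi|$ on $\dO$. Hence $t\mapsto p\circ\phi_t\in L^2(\dO)$ extends holomorphically to a strip around $\R$ of fixed width, where it is bounded by $Ce^k$.

\subsection{Propagation of smallness}
Call an open set $\mathcal O\subset\dO$ \emph{good} if \eqref{good} holds for some $C$ and $\delta$ independent of $k$ and $v$. The set $\Gamma_1$ is good. A finite union of good sets is good, because $\|Bv\|\le Ck^2$.

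Let $\mathcal O$ be good and $\mathcal O'\Subset\mathcal O$. For small real $t$,
\[\|p\circ\phi_t\|_{L^2(\mathcal O')}\le C\|p\|_{L^2(\mathcal O)}.\]
The two-constants theorem in the strip shows that $\phi_t(\mathcal O')$ is good for every fixed $t\in\R$. The union of the good sets is therefore invariant under all our flows. These flows act transitively on each component of $\dO$, and $\Gamma_1$ meets every component. By compactness, $\dO$ is good. \qed

\begin{thebibliography}{99}
\bibitem{AE} J.~Apraiz, L.~Escauriaza, Null-control and measurable sets, \emph{ESAIM COCV} 19 (2013).
\bibitem{Be} C.~A.~Berenstein, An inverse spectral theorem and its relation to the Pompeiu problem, \emph{J. Analyse Math.} 37 (1980).
\bibitem{BST} L.~Brown, B.~Schreiber, B.~A.~Taylor, Spectral synthesis and the Pompeiu problem, \emph{Ann. Inst. Fourier} 23 (1973).
\bibitem{BL} N.~Burq, G.~Lebeau, Mesures de d\'efaut de compacit\'e, application au syst\`eme de Lam\'e, \emph{Ann. Sci. \'Ec. Norm. Sup.} 34 (2001).
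\bibitem{CFS} F.~W.~Chaves-Silva, M.~G.~Ferreira-Silva, D.~A.~Souza, Optimal cost for the null controllability of the Stokes system with controls having $n-1$ components and applications, arXiv:2512.04721.
\bibitem{CMR} S.~Chowdhury, D.~Mitra, M.~Renardy, Null controllability of the incompressible Stokes equations in a 2-D channel using normal boundary control, arXiv:1804.09935.
\bibitem{CG} J.-M.~Coron, S.~Guerrero, Null controllability of the $N$-dimensional Stokes system with $N-1$ scalar controls, \emph{J. Differential Equations} 246 (2009).
\bibitem{CL} J.-M.~Coron, P.~Lissy, Local null controllability of the three-dimensional Navier--Stokes system with a distributed control having two vanishing components, \emph{Invent. Math.} 198 (2014).
\bibitem{Da} C.~M.~Dafermos, On the existence and the asymptotic stability of solutions to the equations of linear thermoelasticity, \emph{Arch. Rational Mech. Anal.} 29 (1968).
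\bibitem{Du} T.~Duyckaerts, Stabilization of the linear system of magnetoelasticity, arXiv:math/0407257.
\bibitem{DM} T.~Duyckaerts, L.~Miller, Resolvent conditions for the control of parabolic equations, \emph{J. Funct. Anal.} 263 (2012).
\bibitem{DZ} S.~Dyatlov, M.~Zworski, Quantum ergodicity for restrictions to hypersurfaces, \emph{Nonlinearity} 26 (2013).
\bibitem{FGIP} E.~Fern\'andez-Cara, S.~Guerrero, O.~Yu.~Imanuvilov, J.-P.~Puel, Local exact controllability of the Navier--Stokes system, \emph{J. Math. Pures Appl.} 83 (2004).
\bibitem{GSW} J.~Galkowski, E.~A.~Spence, J.~Wunsch, Optimal constants in nontrapping resolvent estimates and applications in numerical analysis, \emph{Pure Appl. Anal.} 2 (2020).
\bibitem{GL} P.~G\'erard, \'E.~Leichtnam, Ergodic properties of eigenfunctions for the Dirichlet problem, \emph{Duke Math. J.} 71 (1993).
\bibitem{Gu} J.~Guo, Convex counterexamples to the Schiffer and Pompeiu conjectures in dimensions 2--18, 20, and 21, arXiv:2609.35419.
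\bibitem{Ho} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{Ko} G.~Komatsu, Analyticity up to the boundary of solutions of nonlinear parabolic systems, \emph{Comm. Pure Appl. Math.} 32 (1979).
\bibitem{LR} G.~Lebeau, L.~Robbiano, Contr\^ole exact de l'\'equation de la chaleur, \emph{Comm. PDE} 20 (1995).
\bibitem{LZ} G.~Lebeau, E.~Zuazua, Decay rates for the three-dimensional linear system of thermoelasticity, \emph{Arch. Ration. Mech. Anal.} 148 (1999).
\bibitem{LiZ} J.-L.~Lions, E.~Zuazua, Approximate controllability of a hydro-elastic coupled system, \emph{ESAIM COCV} 1 (1996).
\bibitem{LTT} Y.~Liu, T.~Takahashi, M.~Tucsnak, Single input controllability of a simplified fluid-structure interaction model, \emph{ESAIM COCV} 19 (2013).
\bibitem{Mi} L.~Miller, A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups, \emph{Discrete Contin. Dyn. Syst. B} 14 (2010).
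\bibitem{OP} A.~Osses, J.-P.~Puel, Unique continuation property near a corner and its fluid-structure controllability consequences, \emph{ESAIM COCV} 15 (2009).
\bibitem{PS} V.~Petkov, L.~Stoyanov, \emph{Geometry of Reflecting Rays and Inverse Spectral Problems}, Wiley, 1992.
\bibitem{Uh} K.~Uhlenbeck, Generic properties of eigenfunctions, \emph{Amer. J. Math.} 98 (1976).
\bibitem{Wi} S.~A.~Williams, Analyticity of the boundary for Lipschitz domains without the Pompeiu property, \emph{Indiana Univ. Math. J.} 30 (1981).
\end{thebibliography}
\end{document}
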